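# The phase transition and the invariant measures of the nonlinear stochastic heat equation with colored noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the stochastic heat equation on $\mathbb R^d$, $d\ge3$, driven by a Gaussian noise that is white in time. The spatial covariance may be singular and of long range. For the parabolic Anderson model we prove that the phase transition is sharp: a moment of order $p>1$ stays bounded below a critical coupling $\beta_c$, and the solution decays exponentially above it. For a Lipschitz coefficient $\sigma$, we show that the phase is decided by the slope of $\sigma$ at infinity. If this slope is below $\beta_c$, there is exactly one ergodic invariant law of each mean, and it attracts all ergodic initial measures of that mean. If it is above $\beta_c$ and $\sigma$ vanishes only at zero, all stationary solutions of finite mean die out. The Lipschitz constant is arbitrary. The main tool is a renewal inequality for moments of order less than two.

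## 1. Introduction

This paper concerns the long-time behavior of the equation

$$
\begin{cases}\Big(\dfrac{\partial}{\partial t}-\dfrac12\Delta\Big)u(t,x)=\sigma(u(t,x))\,\dot W(t,x), & t>0,\ x\in\mathbb R^d,\\[2pt] u(0,\cdot)=\mu,\end{cases}\tag{1.1}
$$

where $\sigma$ is globally Lipschitz with $\sigma(0)=0$, $\mu$ is a nonnegative measure, and $\dot W$ is a centered Gaussian noise with covariance $\delta_0(t-s)\Gamma(x-y)$. Throughout, $\Gamma$ is a nonnegative, locally integrable function that is not almost everywhere zero. We assume that $\Gamma(x)=\int e^{i\xi\cdot x}S(\xi)\,d\xi$ in the sense of tempered distributions, for a function $S\ge0$ such that

$$
\Upsilon:=\int_{\mathbb R^d}\frac{S(\xi)}{|\xi|^2}\,d\xi<\infty .\tag{1.2}
$$

This forces $d\ge3$. Examples are the mollified white noises, the long-range kernels $(1+|x|^2)^{-a/2}$ with $a>2$, and the singular kernels $|x|^{-a}e^{-|x|^2}$ with $0<a<2$.

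Under (1.2), the equation can have nontrivial invariant laws. These were constructed and studied by Tessitore and Zabczyk [25], Gu and Li [16], Chen and Eisenberg [3], Gerolla, Hairer and Li [14], and Chen, Ouyang, Tindel and Xia [7]. Recently, Joseph, Khoshnevisan, Kim and Mueller [17] classified the ergodic invariant laws in a weak-noise regime. In these works, $\sigma$ is small enough for a second-moment estimate to close. For interacting diffusions on a lattice, Cox and Greven [11] and Shiga [24] obtained ergodic theorems under a second-moment condition, and Greven and den Hollander [15] went beyond it when $\sigma$ is linear. Two questions are left by these results: for which $\sigma$ do nontrivial invariant laws exist, and what are they when the noise is not weak?

The first question is delicate even for the *parabolic Anderson model* $\sigma(r)=\beta r$. Let $Z^\beta$ be its solution with initial value $1$. One speaks of *weak disorder* if $(Z^\beta(t,0))_{t>0}$ is uniformly integrable, and of *very strong disorder* if $Z^\beta(t,0)$ decays exponentially; see [22, 23]. Each notion defines a critical value of $\beta$. For directed polymers on a lattice, the equality of the two values was conjectured in [1, 9]. It was proved by Junk and Lacoin [20, 21] for independent weights, building on [19]. We know of no such theorem for (1.1) or for noise with long-range correlations.

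We first prove that the two critical values coincide for every $\Gamma$ as above (Theorem 2.3). We then answer both questions in terms of their common value $\beta_c$ (Theorem 2.5). Suppose, for instance, that $\sigma>0$ on $(0,\infty)$ and that $\sigma(r)/r\to\beta$ as $r\to\infty$. If $\beta<\beta_c$, then the ergodic invariant laws form a family $(\nu_\theta)_{\theta\ge0}$ indexed by the mean. If $\beta>\beta_c$, then only the zero solution is left. The case $\beta=\beta_c$ is not treated.

Our starting point is the method of Chen and Dalang [2], extended to $\mathbb R^d$ in [4, 5]. They solve the renewal equation for the second moment instead of estimating it by Gronwall's lemma. This leads to bounds that involve the initial data only through its heat flow. A second-moment equation detects only the $L^2$ threshold, so we replace it by a renewal *inequality* for moments of order $p\in(1,2]$, which relates two values of $\beta$ (Proposition 2.4). The bound by the heat flow is needed to derive this inequality. It also provides the strict $L^1$ contraction behind the classification.

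Several other ingredients come from earlier work. The interpolation in Lemma 3.1 is of the kind used in the comparison theorems of [6, 10, 18]. The fractional-moment criterion is that of Comets and Vargas [8], and Lemma 3.4 adapts a change-of-measure argument of Junk and Lacoin [20]. Coupling in $L^1$ was used to classify invariant laws in [11, 13, 24].

Section 2 contains the statements. The results on the parabolic Anderson model are proved in Section 3, and those on the nonlinear equation in Section 4. The Appendix collects the heat kernel estimates and the proof of the basic moment bound.

## 2. Main results

Let $G_t(x)=(2\pi t)^{-d/2}e^{-|x|^2/(2t)}$ and $P_t\mu=G_t*\mu$. Let $\mathcal M_H$ be the set of nonnegative measures $\mu$ such that $P_t\mu(x)<\infty$ for all $t>0$ and $x$. A function is identified with the measure of which it is the density, and $\langle\cdot,\cdot\rangle$ is the pairing of measures and functions. We write $u_t=u(t,\cdot)$, $\|\cdot\|_p$ for the $L^p(\Omega)$-norm, $(\mathcal F_t)$ for the filtration, and $[\,\cdot\,]$ for quadratic variation. Set $Q=[0,1)^d$ and $Q_z=z+Q$ for $z\in\mathbb Z^d$. Finally, define

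$$
\mathcal E(f,g)=\iint f(x)g(y)\Gamma(x-y)\,dx\,dy,\qquad \mathcal E(f)=\mathcal E(f,f),
$$

$$
k(t)=\int e^{-t|\xi|^2}S(\xi)\,d\xi=\sup_x\,(G_{2t}*\Gamma)(x).
$$

The function $k$ is nonincreasing and $\int_0^\infty k(t)\,dt=\Upsilon$.

### 2.1. A moment bound that is uniform in the initial data

Stochastic integrals are those of Walsh [26] and Dalang [12].

**Definition 2.1.** A *solution* of (1.1) is a predictable random field such that

$$
u(t,x)=P_t\mu(x)+\int_0^t\!\!\int G_{t-s}(x-y)\sigma(u(s,y))\,W(ds,dy),\tag{2.1}
$$

and such that, for some $\nu\in\mathcal M_H$ and every $T$, we have $\|u(t,x)\|_2\le C_TP_t\nu(x)$ for all $t\le T$ and $x$. Random initial measures, independent of the noise, are treated by conditioning.

In the same sense we consider the linear equation

$$
w(t,x)=P_t\mu(x)+\int_0^t\!\!\int G_{t-s}(x-y)\,b(s,y)\,w(s,y)\,W(ds,dy),\tag{2.2}
$$

where $b$ is a predictable field with $|b|\le\Lambda$.

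**Proposition 2.2.** *For $\mu\in\mathcal M_H$, equations (2.1) and (2.2) have unique solutions. The solution $w$ of (2.2) is nonnegative, depends linearly on $\mu$, and has mean $P_t\mu(x)$. For $p\ge2$ and $t\le T$,*

$$
\|w(t,x)\|_p\le C\,P_t\mu(x),\qquad \|w(t,x)-P_t\mu(x)\|_2\le\varepsilon(t)\,P_t\mu(x).\tag{2.3}
$$

*Here $C$ and the function $\varepsilon$ depend only on $p,T,\Lambda$ and $\Gamma$, and $\varepsilon(t)\to0$ as $t\to0$.*

This is the bound of [2, 4, 5], stated for random coefficients. A proof is given in the Appendix.

A solution $u$ of (2.1) solves (2.2) with $b=\sigma(u)/u$. The difference of two solutions $u,v$ solves (2.2) with $b=(\sigma(u)-\sigma(v))/(u-v)$. In both cases we set $0/0=0$. Hence solutions are nonnegative and increase with $\mu$. By uniqueness, they can be restarted at any time. If $\psi\in\mathcal M_H$ and $\langle P_t\mu,\psi\rangle<\infty$, then

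$$
\langle w_r,P_{t-r}\psi\rangle=\langle P_t\mu,\psi\rangle+\int_0^r\!\!\int P_{t-s}\psi(y)\,b(s,y)w(s,y)\,W(ds,dy),\qquad 0\le r\le t,\tag{2.4}
$$

is a continuous martingale with moments of all orders.

### 2.2. The parabolic Anderson model

Let $Z^{\beta,\mu}$ be the solution of (2.2) with $b\equiv\beta\ge0$, and let $Z^\beta=Z^{\beta,1}$. Define

$$
\rho(T,\beta)=\sup_\mu\sum_{z\in\mathbb Z^d}\mathbb E\big[\langle Z_T^{\beta,\mu},1_{Q_z}\rangle^{1/2}\big],
$$

where $\mu$ ranges over the probability measures on $Q$, and set

$$
\beta_c=\inf\{\beta:\ \rho(T,\beta)<1\text{ for some }T\ge1\},\qquad p_0=1+\frac1{32(d+1)} .
$$

**Theorem 2.3 (Sharp phase transition).** *We have $\Upsilon^{-1/2}\le\beta_c<\infty$. Moreover:*

1. *If $\beta<\beta_c$, then $\sup_{t>0}\mathbb E[Z^\beta(t,0)^{p_0}]<\infty$.*
2. *If $\beta>\beta_c$, then $\mathbb E[Z^\beta(t,0)^{1/2}]\le Ce^{-ct}$ for some $c,C>0$ and all $t>0$.*

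Thus $\beta_c$ is the critical value both for weak disorder and for very strong disorder. We have not tried to optimize $p_0$. The lattice results of [20, 21] give a better exponent and also cover the critical point.

By Itô's isometry, $f(t,x)=\mathbb E[Z^\beta(t,0)Z^\beta(t,x)]$ solves the renewal equation

$$
f(t,\cdot)=1+\beta^2\int_0^tG_{2(t-s)}*\big(\Gamma f(s,\cdot)\big)\,ds .
$$

For $p<2$, no closed equation is available for $A_{p,\beta}(t):=\mathbb E[Z^\beta(t,0)^p]$. Inequalities (3.3) and (3.5) below take its place and give the following result.

**Proposition 2.4.** *Let $1<p\le2$ and $0<\beta'<\beta$. If $\int_0^\infty e^{-\lambda t}A_{p,\beta}(t)\,dt<\infty$ for every $\lambda>0$, then $\sup_tA_{p,\beta'}(t)<\infty$.*

Proposition 2.4 and Theorem 2.3 are proved in Sections 3.2 and 3.4.

### 2.3. Invariant laws of the nonlinear equation

The words *stationary* and *ergodic* refer to spatial translations. A stationary random measure $\mu$ has *mean* $\mathbb E[\mu(Q)]$. If the mean is finite, then $\mu\in\mathcal M_H$ almost surely. An *invariant law* is the law of a stationary random measure of finite mean such that the solution $u_t$ has this same law for all $t$.

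Extend $W$ to negative times, and let $u^{\theta,s}$ be the solution started at time $s$ from the constant $\theta\ge0$. Set

$$
\overline\beta=\limsup_{r\to\infty}\frac{|\sigma(r)|}{r},\qquad \underline\beta=\liminf_{r\to\infty}\frac{\sigma(r)}{r}.
$$

**Theorem 2.5 (Existence, classification and extinction).**

1. *Suppose that $\overline\beta<\beta_c$. For every $\theta\ge0$, the limit*
$$U_\theta(t,x)=\lim_{s\to-\infty}u^{\theta,s}(t,x)$$
*exists in $L^1(\Omega)$. It has mean $\theta$, belongs to $L^{p_0}(\Omega)$, and is nondecreasing in $\theta$. The law $\nu_\theta$ of $U_\theta(0,\cdot)$ is an ergodic invariant law. If $\mu$ is stationary and ergodic with mean $\theta$, then*
$$\lim_{t\to\infty}\mathbb E\,|u(t,x)-U_\theta(t,x)|=0 .\tag{2.5}$$
*The invariant laws are exactly the mixtures $\int\nu_\theta\,\pi(d\theta)$, where $\pi$ is a probability measure on $[0,\infty)$ with finite mean.*

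2. *Suppose that $\underline\beta>\beta_c$ and that $\sigma>0$ on $(0,\infty)$. For every stationary $\mu$ of finite mean, $\mathbb E[u(t,x)^{1/2}]\to0$ as $t\to\infty$. In particular, the only invariant law is that of the zero measure.*

The proof is in Section 4. The positivity assumption in part 2 is needed, since every zero of $\sigma$ is a constant solution.

**Example 2.6.** If $\sigma(r)=\lambda r/(1+r)$, then part 1 applies for every $\lambda$, even when the linearization at zero is in very strong disorder. If $\sigma(r)=\lambda r^2/(1+r)$, then part 1 applies for $0<\lambda<\beta_c$ and part 2 for $\lambda>\beta_c$. In the latter case arbitrarily small constant data die out, although $\sigma'(0)=0$.

**Remark 2.7 (Signed solutions).** Let $\sigma$ be any Lipschitz function on $\mathbb R$, with no condition at zero, and suppose that $\limsup_{|r|\to\infty}|\sigma(r)/r|<\Upsilon^{-1/2}$. Then part 1 holds for all $\theta\in\mathbb R$ and for signed measures whose total variation has finite mean. This covers every bounded Lipschitz $\sigma$. The changes in the proof are given at the end of Section 4.1.

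## 3. Proof of the sharp phase transition

For a finite measure $\mu$, write $M_t^{\beta,\mu}=\langle Z_t^{\beta,\mu},1\rangle$. By (2.4), this is a martingale.

### 3.1. An interpolation formula

**Lemma 3.1.** *Let $\mu,\psi\in\mathcal M_H$ satisfy $\langle P_T\mu,\psi\rangle<\infty$. Let $w$ solve (2.2), and let $Z=Z^{\beta,\psi}$ be driven by an independent noise. Set $Y_s=\langle w_s,Z_{T-s}\rangle$. If $\Phi\in C^2([0,\infty))$ has a bounded second derivative, then*

$$
\begin{aligned}
&\mathbb E\,\Phi(\langle w_T,\psi\rangle)-\mathbb E\,\Phi(\langle\mu,Z_T\rangle)\\
&\qquad=\frac12\int_0^T\mathbb E\Big[\Phi''(Y_s)\big\{\mathcal E(b_sw_sZ_{T-s})-\beta^2\mathcal E(w_sZ_{T-s})\big\}\Big]ds .
\end{aligned}\tag{3.1}
$$

*Proof.* Take a partition $0=s_0<\dots<s_n=T$. For $r\in(s_i,s_{i+1})$, put

$$
\widetilde w_r=P_{r-s_i}w_{s_i},\qquad \widetilde Z_r=P_{s_{i+1}-r}Z_{T-s_{i+1}},\qquad \Xi_i=\langle P_{s_{i+1}-s_i}w_{s_i},Z_{T-s_{i+1}}\rangle .
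$$

Given $Z$, the process $\langle w_r,\widetilde Z_r\rangle$ is, by (2.4), a martingale that runs from $\Xi_i$ to $Y_{s_{i+1}}$. Given $w$, the process $\langle\widetilde w_r,Z_{T-r}\rangle$, with $r$ decreasing, is a martingale that runs from $\Xi_i$ to $Y_{s_i}$. Apply Itô's formula to both, subtract, and sum over $i$. The left-hand side of (3.1) is then equal to

$$
\frac12\int_0^T\mathbb E\Big[\Phi''(\langle w_r,\widetilde Z_r\rangle)\,\mathcal E(b_rw_r\widetilde Z_r)-\beta^2\Phi''(\langle\widetilde w_r,Z_{T-r}\rangle)\,\mathcal E(\widetilde w_rZ_{T-r})\Big]dr .
$$

As the mesh tends to zero, $\widetilde w_r(x)\to w(r,x)$ and $\widetilde Z_r(x)\to Z(T-r,x)$ in every $L^p(\Omega)$, because the differences are stochastic integrals over vanishing time intervals. By (2.3), their norms are at most $CP_r\mu(x)$ and $CP_{T-r}\psi(x)$. Lemma A.1 therefore justifies dominated convergence. ∎

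**Corollary 3.2.** *Let $\mu$ and $\psi$ be as in Lemma 3.1.*

1. *The variables $\langle Z_T^{\beta,\mu},\psi\rangle$ and $\langle\mu,Z_T^{\beta,\psi}\rangle$ have the same law.*
2. *If $|b|\le\beta$ and $\Phi$ is continuous and convex with polynomial growth, then $\mathbb E\,\Phi(\langle w_T,\psi\rangle)\le\mathbb E\,\Phi(\langle\mu,Z_T^{\beta,\psi}\rangle)$.*

*In particular, $\rho(T,\beta)$ is nonincreasing in $\beta$.*

*Proof.* For part 1, take $b\equiv\beta$ in (3.1). For part 2, note that $\mathcal E(bf)\le\beta^2\mathcal E(f)$ for $f\ge0$, since $\Gamma\ge0$. Then approximate $\Phi$ by smooth convex functions with bounded second derivatives. The last assertion follows with $\Phi(y)=-\sqrt y$. ∎

### 3.2. Proof of Proposition 2.4

Write $Z=Z^\beta$ and $A=A_{p,\beta}$, and note that $A\ge1$. We need a two-point estimate that is uniform in time.

**Lemma 3.3.** *For each $R>0$ there is $c>0$ such that*

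$$
\mathbb E\big[(Z(t,x)Z(t,y))^{p/2}\big]\ge cA(t)\qquad\text{for all }t\ge1\text{ and }|x-y|\le R .
$$

*Proof.* Let $\mathbb E'$ denote expectation given $\mathcal F_{t-1}$, and let $J=P_1Z_{t-1}$. We may assume that $J$ is not identically zero. Set

$$
X=\frac{Z(t,x)Z(t,y)}{J(x)J(y)} .
$$

The conditional covariance of $Z(t,x)$ and $Z(t,y)$ is nonnegative, so $\mathbb E'X\ge1$. By (2.3), $\mathbb E'X^2\le C$. Hölder's inequality then gives $\mathbb E'X^{p/2}\ge c$.

Let $\bar x=(x+y)/2$. Since $G_1(x-z)G_1(y-z)=e^{-|x-y|^2/4}G_1(\bar x-z)^2$, the Cauchy–Schwarz inequality gives $J(x)J(y)\ge e^{-R^2/4}J(\bar x)^2$. Finally, $\mathbb E'[Z(t,\bar x)^p]\le CJ(\bar x)^p$ by (2.3). Combine these bounds and take expectations. ∎

*Proof of Proposition 2.4.* Let $w=Z^{\beta',\delta_0}$ and $M_t=\langle w_t,1\rangle$. By Corollary 3.2, $\mathbb E[M_t^p]=A_{p,\beta'}(t)$. Set

$$
f(y)=(1+y)^{p-2},\qquad I(t)=\mathbb E[f(M_t)\,\mathcal E(w_t)] .
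$$

By (2.3), $I\le Ck$ on bounded time intervals, so $I$ is locally integrable. Itô's formula gives

$$
\mathbb E[(1+M_T)^p]=2^p+\tfrac12p(p-1)\beta'^2\int_0^TI(t)\,dt .\tag{3.2}
$$

It suffices to show that $\int_0^\infty I<\infty$. Split $\Gamma$ into $\Gamma_{\rm near}=\Gamma1_{\{|x|\le R\}}$ and $\Gamma_{\rm far}=\Gamma1_{\{|x|>R\}}$, and write $I=I_{\rm near}+I_{\rm far}$ accordingly.

*Step 1. The near part.* Apply Lemma 3.1 with $\mu=\delta_0$, $b\equiv\beta'$, $\psi=1$ and $\Phi(y)=(1+y)^p$, so that $Z$ is independent of $w$. Since $\mathbb E[(1+Z(T,0))^p]\le2^pA(T)$,

$$
2^pA(T)\ge\tfrac12p(p-1)(\beta^2-\beta'^2)\int_0^T\mathbb E\big[f(Y_s)\,\mathcal E(w_sZ_{T-s})\big]ds .
$$

Fix $s\le T-1$ and $|x-y|\le R$. Let $\mathbb E'$ now denote expectation given $w$, and put $X=Z(T-s,x)Z(T-s,y)$. By Minkowski's inequality and the stationarity of $Z$,

$$
\mathbb E'[(1+Y_s)^p]\le(1+M_s)^pA(T-s).
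$$

By Lemma 3.3 and Hölder's inequality,

$$
cA(T-s)\le\mathbb E'[X^{p/2}]\le\big(\mathbb E'[f(Y_s)X]\big)^{p/2}\big((1+M_s)^pA(T-s)\big)^{1-p/2}.
$$

Hence $\mathbb E'[f(Y_s)X]\ge c^{2/p}f(M_s)A(T-s)$. Integrating against $w_s(x)w_s(y)\Gamma_{\rm near}(x-y)$, we obtain the renewal inequality

$$
A(T)\ge c_R\int_0^{T-1}A(T-s)\,I_{\rm near}(s)\,ds,\qquad T\ge1,\tag{3.3}
$$

with $c_R>0$. Take Laplace transforms:

$$
\int_0^\infty e^{-\lambda t}A(t)\,dt\ge c_R\int_1^\infty e^{-\lambda t}A(t)\,dt\int_0^\infty e^{-\lambda s}I_{\rm near}(s)\,ds .
$$

The two integrals of $A$ are finite by hypothesis. Their ratio tends to $1$ as $\lambda\to0$, because $A\ge1$ and $A$ is bounded on $[0,1]$. Therefore

$$
\int_0^\infty I_{\rm near}(s)\,ds\le1/c_R .\tag{3.4}
$$

*Step 2. The far part.* Let $\kappa_R(t)=\sup_x(G_{2t}*\Gamma_{\rm far})(x)$. Fix $t$ and consider the nonnegative martingales $N_r(x)=P_{t-r}w_r(x)$, $0\le r\le t$. Apply Itô's formula to $f(M_r)N_r(x)N_r(y)$. The terms containing $f'$ have nonpositive expectation, because $f'\le0$ and $[M,N(x)]$ is nondecreasing. Also $f''(y)\le2f(y)/(1+y)^2$. Thus

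$$
\begin{aligned}
\mathbb E[f(M_t)w(t,x)w(t,y)]\le{}&G_t(x)G_t(y)+\mathbb E\int_0^t\frac{f(M_r)N_r(x)N_r(y)}{(1+M_r)^2}\,d[M]_r\\
&+\mathbb E\int_0^tf(M_r)\,d[N(x),N(y)]_r .
\end{aligned}
$$

We integrate this against $\Gamma_{\rm far}(x-y)\,dx\,dy$. We have $d[M]_r=\beta'^2\mathcal E(w_r)\,dr$ and, by the semigroup property,

$$
\iint N_r(x)N_r(y)\Gamma_{\rm far}(x-y)\,dx\,dy\le\kappa_R(t-r)M_r^2,
$$

$$
\iint d[N(x),N(y)]_r\,\Gamma_{\rm far}(x-y)\,dx\,dy\le\beta'^2\kappa_R(t-r)\,\mathcal E(w_r)\,dr .
$$

This gives a second renewal inequality,

$$
I_{\rm far}(t)\le\kappa_R(t)+2\beta'^2\int_0^t\kappa_R(t-r)\,I(r)\,dr .\tag{3.5}
$$

*Step 3. Conclusion.* By Lemma A.2, we can choose $R$ so that $2\beta'^2\int_0^\infty\kappa_R\le1/2$. Then (3.4) and (3.5) give

$$
\int_0^TI\le\frac1{c_R}+\Upsilon+\frac12\int_0^TI\qquad\text{for all }T.
$$

Hence $\int_0^\infty I<\infty$, and (3.2) completes the proof. ∎

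### 3.3. Moments when the finite-volume criterion fails

**Lemma 3.4.** *If $\rho(T,\beta)\ge1$ for all $T\ge1$, then $A_{p_0,\beta}(t)\le C(1+t)^{1/4}$.*

*Proof.* Let $\delta=1/(8(d+1))$, so that $p_0=1+\delta/4$. Let $X_s=M_s^{\beta,1_Q}$, which has mean one.

*Step 1.* We claim that there is $L_0\ge1$ such that

$$
\mathbb E[X_s;\,X_s>L]\le L^{-\delta/2}\qquad\text{whenever }L\ge\max(L_0,s^{1/\delta}).\tag{3.6}
$$

Suppose that $L\ge1$, $s\le L^\delta$ and $q:=\mathbb E[X_s;X_s>L]>L^{-\delta/2}$. We will deduce that $\rho(T,\beta)<1$ for some $T$ if $L$ is large. The constants in this step depend only on $d$.

Put $n=\lceil L^\delta\rceil$, $t_j=j(s+1)$ and $T=t_n$, so that $L^\delta\le T\le4L^{2\delta}$. Let $\mathbb B=\{z\in\mathbb Z^d:|z|\le T\}$. Let $X^{j,z}$ be the total mass at time $t_{j+1}$ of the solution started from $1_{Q_z}$ at time $t_j+1$. Define

$$
B_j=\{X^{j,z}>L\text{ for some }z\in\mathbb B\},\qquad B=B_0\cup\dots\cup B_{n-1}.
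$$

By Markov's inequality, $\mathbb P(B)\le CT^{d+1}/L$.

Let $\mu$ be a probability measure on $Q$, and write $w=Z^{\beta,\mu}$ and $M=M^{\beta,\mu}$. The event $B_j$ depends only on the noise in $[t_j+1,t_{j+1}]$. By linearity, when we compute $\mathbb E[M_{t_{j+1}}1_{B_j}\mid\mathcal F_{t_j}]$, we may replace $w_{t_j+1}$ by its conditional mean, which satisfies

$$
P_1w_{t_j}\ge c\sum_z\langle w_{t_j},1_{Q_z}\rangle1_{Q_z}.
$$

Therefore

$$
\mathbb E[M_{t_{j+1}}1_{B_j}\mid\mathcal F_{t_j}]\ge cq\sum_{z\in\mathbb B}\langle w_{t_j},1_{Q_z}\rangle .
$$

The expected mass of $w_{t_j}$ in the cells outside $\mathbb B$ is at most $Ce^{-cT}$. So the numbers $a_j=\mathbb E[M_{t_j};\,(B_0\cup\dots\cup B_{j-1})^c]$ satisfy $a_{j+1}\le(1-cq)a_j+Ce^{-cT}$. It follows that

$$
\mathbb E[M_T;B^c]\le e^{-cL^{\delta/2}}+CTe^{-cT}.
$$

By the Cauchy–Schwarz inequality, $\mathbb E[M_T^{1/2}]\le\mathbb P(B)^{1/2}+\mathbb E[M_T;B^c]^{1/2}$. We use this for the cells in $\mathbb B$, and Jensen's inequality for the others:

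$$
\rho(T,\beta)\le CT^d\Big[(T^{d+1}/L)^{1/2}+\big(e^{-cL^{\delta/2}}+Te^{-cT}\big)^{1/2}\Big]+Ce^{-cT}\le CL^{-1/8}.
$$

This contradicts the hypothesis when $L$ is large, and (3.6) follows.

*Step 2.* By (3.6),

$$
\mathbb E[X_s^{p_0}]=(p_0-1)\int_0^\infty L^{p_0-2}\,\mathbb E[X_s;X_s>L]\,dL\le C+s^{1/4}.
$$

By Corollary 3.2, each $\langle Z_s^\beta,1_{Q_z}\rangle$ has the law of $X_s$. Applying (2.3) conditionally on $\mathcal F_s$, we get

$$
\|Z^\beta(s+1,0)\|_{p_0}\le C\|P_1Z_s^\beta(0)\|_{p_0}\le C\|X_s\|_{p_0}\sum_z\sup_{Q_z}G_1 .
$$

The sum is finite, and times $t\le1$ are covered by (2.3). ∎

### 3.4. Proof of Theorem 2.3

*Part 1.* Let $0<\beta<\beta_1<\beta_c$. Lemma 3.4 applies to $\beta_1$, and Proposition 2.4 then shows that $A_{p_0,\beta}$ is bounded.

*Part 2.* By Corollary 3.2, there is $T$ with $\rho(T,\beta)<1$. Let $m_t=\langle Z_t^\beta,1_Q\rangle$. Decompose $Z_t^\beta$ into its restrictions to the cells $Q_z$. Linearity, the subadditivity of the square root and stationarity give

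$$
\mathbb E[m_{t+T}^{1/2}]\le\rho(T,\beta)\,\mathbb E[m_t^{1/2}].
$$

For any stationary solution $u$ of (1.1) and $1\le r\le T+1$, Jensen's inequality gives

$$
\mathbb E[u(t+r,0)^{1/2}]\le\mathbb E\big[(P_ru_t(0))^{1/2}\big]\le\sum_z\sup_{Q_z}G_r^{1/2}\;\mathbb E[\langle u_t,1_Q\rangle^{1/2}]\le C_T\,\mathbb E[\langle u_t,1_Q\rangle^{1/2}].\tag{3.7}
$$

These two estimates prove the exponential decay.

*Bounds on $\beta_c$.* If $\beta^2\Upsilon<1$, then Itô's isometry gives $A_{2,\beta}\le(1-\beta^2\Upsilon)^{-1}$. Since $\mathbb E[Z^{1/2}]\ge\mathbb E[Z^2]^{-1/2}$ for a nonnegative variable $Z$ of mean one, part 2 shows that $\beta\le\beta_c$.

For the upper bound, let $\mathcal X$ be the stochastic exponential of $-\int_0^t\!\int G_1(y)W(ds,dy)$. The function $h=G_1*\Gamma$ is bounded, continuous and positive. By Itô's formula, $g(t,x)=\mathbb E[Z^{\beta,\mu}(t,x)\mathcal X_t]$ is the mild solution of $\partial_tg=\frac12\Delta g-\beta hg$. So, for a Brownian motion $B$ with initial law $\mu$,

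$$
\big(\mathbb E[(M_1^{\beta,\mu})^{1/2}]\big)^2\le\mathbb E[\mathcal X_1^{-1}]\,\mathbb E[M_1^{\beta,\mu}\mathcal X_1]=C\,\mathbb E\exp\Big(-\beta\int_0^1h(B_s)\,ds\Big).
$$

This tends to zero as $\beta\to\infty$, uniformly over probability measures $\mu$ on $Q$. The terms in $\rho(1,\beta)$ are also bounded by $\sup_\mu\langle P_1\mu,1_{Q_z}\rangle^{1/2}$, which is summable in $z$. Hence $\rho(1,\beta)\to0$ and $\beta_c<\infty$. ∎

## 4. Proof of the results on invariant laws

### 4.1. The subcritical case

Let $\phi_R=(2R)^{-d}1_{[-R,R]^d}$. The first lemma holds for every Lipschitz $\sigma$.

**Lemma 4.1.** *Let $u,v$ be solutions driven by the same noise, whose initial values are jointly stationary random functions with finite first moments. Then $D(t)=\mathbb E|u(t,0)-v(t,0)|$ is nonincreasing. Moreover, there are constants $s_0>0$ and $C_R$, independent of the initial values, such that*

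$$
D(t)\le\mathbb E|\langle u_t-v_t,\phi_R\rangle|+C_R\big(D(t)-D(t+s_0)\big)\qquad\text{for all }t\ge0\text{ and }R>0.\tag{4.1}
$$

*Proof.* Let $w^\pm$ solve (2.2) from time $t$, with $b=(\sigma(u)-\sigma(v))/(u-v)$ and initial values $(u_t-v_t)_\pm$. Then $u-v=w^+-w^-$, and $w^++w^-$ has mean $D(t)$. Hence

$$
D(t)-D(t+s)=2\,\mathbb E\big[(w^+\wedge w^-)(t+s,0)\big]\ge0 .
$$

Choose $s_0$ so that $\varepsilon(s_0)\le1/4$ in (2.3), and let $J^\pm=P_{s_0}(u_t-v_t)_\pm(0)$. Given $\mathcal F_t$, Chebyshev's inequality shows that both bounds $w^\pm(t+s_0,0)\ge J^\pm/2$ hold with probability at least $1/2$. Therefore

$$
D(t)-D(t+s_0)\ge\tfrac12\,\mathbb E[J^+\wedge J^-].
$$

Now $J^\pm\ge c_R\langle(u_t-v_t)_\pm,\phi_R\rangle$ for some $c_R>0$. Inequality (4.1) follows from the identity

$$
\langle|f|,\phi_R\rangle=|\langle f,\phi_R\rangle|+2\big(\langle f_+,\phi_R\rangle\wedge\langle f_-,\phi_R\rangle\big)
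$$

with $f=u_t-v_t$. ∎

Assume now that $\overline\beta<\beta_c$. Fix $\beta\in(\overline\beta,\beta_c)$ and $K>0$ such that $|\sigma(r)|\le\beta(r+K)$ for all $r\ge0$. Then $u+K$ solves (2.2) with $|b|\le\beta$.

**Lemma 4.2.** *There are numbers $\eta_R$, tending to zero as $R\to\infty$, such that for deterministic initial values $0\le u_0\le N$,*

$$
\sup_{t\ge0}\mathbb E\,|\langle u_t-P_tu_0,\phi_R\rangle|\le(N+K)\,\eta_R .
$$

*Proof.* Write $p=p_0$, $v_0=u_0+K$ and $M^R=M^{\beta,\phi_R}$. Consider the martingale $L_r=\langle Z_r^{\beta,\phi_R},P_{t-r}v_0\rangle$. Corollary 3.2, applied to $u+K$ with $\Phi(y)=|y-L_0|$, gives

$$
\mathbb E|\langle u_t-P_tu_0,\phi_R\rangle|\le\mathbb E|L_t-L_0| .
$$

Since $\Gamma\ge0$, we have $[L]_t\le(N+K)^2[M^R]_t$. By the Burkholder–Davis–Gundy and Doob inequalities, the right-hand side is at most $C(N+K)\|M_t^R-1\|_p$.

It remains to show that $\sup_t\|M_t^R-1\|_p\to0$. By linearity, $M^R=\int\phi_R(x)M^{\beta,\delta_x}\,dx$. So, for each $t_0$,

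$$
\sup_t\|M_t^R-1\|_p\le\sup_{t\ge t_0}\|M_t^{\beta,\delta_0}-M_{t_0}^{\beta,\delta_0}\|_p+\|M_{t_0}^R-1\|_2 .
$$

The martingale $M^{\beta,\delta_0}$ is bounded in $L^p(\Omega)$ by Theorem 2.3 and Corollary 3.2. Hence the first term is small when $t_0$ is large. By (2.3), the square of the second is at most

$$
C_{t_0}\int_0^{t_0}\mathcal E(P_s\phi_R)\,ds\le C_{t_0}\int|\widehat\phi_R(\xi)|^2\,\frac{S(\xi)}{|\xi|^2}\,d\xi,
$$

which tends to zero as $R\to\infty$ by (1.2). ∎

*Proof of Theorem 2.5, part 1.*

*Step 1. Construction.* Let $s'<s$. Apply Lemma 4.1 from time $s$ to $u^{\theta,s}$ and $u^{\theta,s'}$, for which $D\le2\theta$. By Lemma 4.2, the first term on the right of (4.1) is at most $2(\theta+K)\eta_R$. Among $n$ consecutive time intervals of length $s_0$, there is one on which $D$ decreases by at most $2\theta/n$. Since $D$ is nonincreasing,

$$
\mathbb E|u^{\theta,s}(t,x)-u^{\theta,s'}(t,x)|\le2(\theta+K)\eta_R+2C_R\theta/n\qquad\text{for }t\ge s+ns_0 .
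$$

So the limit $U_\theta$ exists in $L^1(\Omega)$, uniformly in $x$. It has mean $\theta$, increases with $\theta$, and is stationary in space and time. Corollary 3.2 with $\psi=\delta_x$ gives

$$
\|u^{\theta,s}(t,x)\|_{p_0}\le(\theta+K)\sup_rA_{p_0,\beta}(r)^{1/p_0},
$$

and this bound passes to the limit by Fatou's lemma.

By Lemma 4.1, the solution started from $U_\theta(0,\cdot)$ is the $L^1(\Omega)$-limit of $u^{\theta,s}$ as $s\to-\infty$. It is therefore $U_\theta$, and $\nu_\theta$ is invariant. The noise has a spectral density, so it is mixing under spatial translations. Since $U_\theta$ is a translation-covariant function of the noise, $\nu_\theta$ is ergodic.

*Step 2. Attraction.* Let $\mu$ be ergodic with mean $\theta$. The product of an ergodic system and a mixing one is ergodic, so $u_1$ is ergodic. Let $u^N$ be the solution started from $u_1\wedge N$ at time $1$, and let $\theta_N$ be its mean. Then $\mathbb E|u-u^N|=\theta-\theta_N\to0$ as $N\to\infty$. By Lemma 4.2, Jensen's inequality and stationarity,

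$$
\sup_{t\ge1}\mathbb E|\langle u_t,\phi_R\rangle-\theta|\le2(\theta-\theta_N)+(N+K)\eta_R+\mathbb E|\langle u_1\wedge N,\phi_R\rangle-\theta_N| .
$$

By the ergodic theorem, the left-hand side tends to zero as $R\to\infty$.

Apply (4.1), from time $1$, to $u$ and $v=u^{\theta,0}$. Let $t\to\infty$ and then $R\to\infty$. We obtain $D(t)\to0$. On the other hand,

$$
\mathbb E|u^{\theta,0}(t,x)-U_\theta(t,x)|=\mathbb E|u^{\theta,-t}(0,x)-U_\theta(0,x)|\to0 .
$$

This proves (2.5).

*Step 3. Classification.* Mixtures of the laws $\nu_\theta$ are invariant. Conversely, decompose an invariant law into ergodic components, and let $\pi$ be the distribution of their means. By (2.5), the law of $u_t$ converges to $\int\nu_\theta\,\pi(d\theta)$. As this law does not depend on $t$, it equals the mixture. ∎

*Proof of Remark 2.7.* Existence and uniqueness follow as in the Appendix, with $\nu=|\mu|+dx$. Choose $\ell<\Upsilon^{-1/2}$ and $K$ such that $|\sigma(r)|\le\ell|r|+K$. If $|u_0|\le N$, then $V=\sup_{t\le T,\,x}\|u(t,x)\|_2$ satisfies $V\le N+\Upsilon^{1/2}(\ell V+K)$. So $V$ is bounded uniformly in $T$, and

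$$
\operatorname{Var}\langle u_t,\phi_R\rangle\le(\ell V+K)^2\int|\widehat\phi_R(\xi)|^2\,\frac{S(\xi)}{|\xi|^2}\,d\xi .
$$

This replaces Lemma 4.2. Steps 1–3 then apply, with the bound $D\le2V$ in Step 1 and truncation at $\pm N$ in Step 2. ∎

### 4.2. The supercritical case

Assume the hypotheses of part 2. Fix $\beta\in(\beta_c,\underline\beta)$ and $K$ such that $\sigma(r)\ge\beta r$ for $r\ge K$. Fix $T\ge1$ and $\rho'$ with $\rho(T,\beta)<\rho'<1$. The first lemma shows that the criterion $\rho<1$ survives if the noise is weakened where the solution is small.

**Lemma 4.3.** *For each $\Lambda$ there is $\eta>0$ with the following property. Let $w$ solve (2.2), where $\mu$ is a probability measure on $Q$ and $0\le b\le\Lambda$. If $b\ge\beta$ wherever $w\ge\eta$, then*

$$
\sum_z\mathbb E\big[\langle w_T,1_{Q_z}\rangle^{1/2}\big]\le\rho' .
$$

*Proof.* The hypothesis implies that

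$$
\big(\beta^2-b_s(x)b_s(y)\big)w_s(x)w_s(y)\le\beta^2\eta\,\big(w_s(x)+w_s(y)\big).
$$

Apply Lemma 3.1 with $\psi=1_{Q_z}$ and $\Phi(y)=\sqrt{y+\epsilon}$. The right-hand side of (3.1) is at most

$$
C\epsilon^{-3/2}\eta\int_0^T\mathbb E\,\mathcal E(w_sZ_{T-s},Z_{T-s})\,ds .
$$

By (2.3), the integrand is at most $C\,\mathcal E(P_s\mu,P_{T-s}1_{Q_z})\le C\sup(\Gamma*1_Q)\le Ck(1)$. Together with Corollary 3.2, this gives

$$
\mathbb E[\langle w_T,1_{Q_z}\rangle^{1/2}]\le\mathbb E[\langle Z_T^{\beta,\mu},1_{Q_z}\rangle^{1/2}]+\sqrt\epsilon+C\epsilon^{-3/2}\eta .
$$

Use this for $|z|\le n$, and the bound $\langle P_T\mu,1_{Q_z}\rangle^{1/2}$ for $|z|>n$. Choose $n$ large, then $\epsilon$ small, and then $\eta$ small. ∎

The second lemma shows that a small mass can become large.

**Lemma 4.4.** *For all $\delta,H>0$ there is $c>0$ such that, for every $\mu\in\mathcal M_H$ with $\mu(Q)\ge\delta$,*

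$$
\mathbb P\Big(\max_{z\in\{-1,0,1\}^d}\langle u_T,1_{Q_z}\rangle>H\Big)\ge c .
$$

*Proof.* By monotonicity, we may assume that $\mu$ is carried by $Q$ and has mass $\delta$. Let

$$
\chi(x)=\prod_{i=1}^d\cos^4\!\big(\tfrac\pi3(x_i-\tfrac12)\big)\quad\text{on }[-1,2]^d,
$$

and $\chi=0$ elsewhere. Then $\chi\in C^2$, $0\le\chi\le1$, $\frac12\Delta\chi\ge-C\chi$, and $\chi\ge c_0>0$ on $Q$.

Define $\delta'$ by $\delta'\int\chi=c_0\delta/2$. Since $\sigma>0$ on $(0,\infty)$ and $\underline\beta>0$, there is $c_1>0$ such that $\sigma(r)\ge c_1(r-\delta')$ for all $r\ge0$. Let $c_2>0$ be the minimum of $G_1*\Gamma$ on $[-1,2]^d$. Let $\mathcal X$ be the stochastic exponential of $N\int_0^t\!\int G_1(y)W(ds,dy)$, and set $g(t)=\mathbb E[\mathcal X_t\langle u_t,\chi\rangle]$.

Itô's formula and the weak form of (2.1) give, for almost every $t$,

$$
g'(t)=\mathbb E\Big[\mathcal X_t\big\{\tfrac12\langle u_t,\Delta\chi\rangle+N\langle\sigma(u_t),\chi\,(G_1*\Gamma)\rangle\big\}\Big]\ge-Cg(t)+Nc_1c_2\big(g(t)-c_0\delta/2\big).
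$$

Since $g(0)\ge c_0\delta$, it follows for large $N$ that $g(T)\ge c_0\delta\exp\{(Nc_1c_2/2-C)T\}$. Put $H'=3^dH$ and fix $N$ so that $g(T)\ge2H'$. Then

$$
2H'\le g(T)\le H'+\|\mathcal X_T\|_4\,\|\langle u_T,\chi\rangle\|_4\,\mathbb P\big(\langle u_T,\chi\rangle>H'\big)^{1/2}.
$$

Both norms are bounded uniformly in $\mu$, the second by (2.3). If $\langle u_T,\chi\rangle>H'$, then one of the $3^d$ cells has mass greater than $H$. ∎

*Proof of Theorem 2.5, part 2.* Take $\eta$ from Lemma 4.3, with $\Lambda$ equal to the Lipschitz constant of $\sigma$. Set

$$
H=K/\eta,\qquad F(m)=\min\big(m,\sqrt{Hm}\big),\qquad m_t=\langle u_t,1_Q\rangle .
$$

The function $F$ is concave and vanishes at zero, so it is subadditive.

Let $w^z$ solve (2.2) from time $t$, with $b=\sigma(u)/u$ and initial value $u_t1_{Q_z}$. Then $u=\sum_zw^z$ after time $t$. By subadditivity and stationarity,

$$
\mathbb E\,F(m_{t+T})\le\sum_z\mathbb E\,F(\langle w^z_{t+T},1_Q\rangle)=\sum_z\mathbb E\,F(\langle w^0_{t+T},1_{Q_z}\rangle).
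$$

Condition the last sum on $\mathcal F_t$. If $m_t\le H$, then it is at most $m_t=F(m_t)$, because $F(m)\le m$ and the mean mass is conserved.

If $m_t>H$, then $w^0/m_t$ satisfies the hypotheses of Lemma 4.3. Indeed, $w^0/m_t\ge\eta$ implies $u\ge w^0\ge K$, and hence $b\ge\beta$. Since $F(m)\le\sqrt{Hm}$, the conditional sum is then at most $\rho'\sqrt{Hm_t}=\rho'F(m_t)$. Therefore

$$
\mathbb E\,F(m_{t+T})\le\mathbb E\,F(m_t)-(1-\rho')H\,\mathbb P(m_t>H).
$$

It follows that $\sum_n\mathbb P(m_{nT}>H)<\infty$. By Lemma 4.4 and stationarity, for every $\delta>0$,

$$
c\,\mathbb P(m_{nT}\ge\delta)\le3^d\,\mathbb P(m_{(n+1)T}>H)\to0 .
$$

So $m_{nT}\to0$ in probability. As $\mathbb E[m_{nT}]$ is constant, $\mathbb E[m_{nT}^{1/2}]\to0$. By (3.7), $\mathbb E[u(t,x)^{1/2}]\to0$. ∎

## Appendix

**Lemma A.1.** *For $\mu,\psi\in\mathcal M_H$ and $0<s<t$,*

$$
\mathcal E(P_s\mu\cdot P_{t-s}\psi)\le\langle P_t\mu,\psi\rangle^2\,\big\{k(s/2)+k((t-s)/2)\big\}.
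$$

*Proof.* Let $r=s(t-s)/t$. The identity

$$
G_s(y-x_1)G_{t-s}(x_2-y)=G_t(x_2-x_1)\,G_r\Big(y-\frac{(t-s)x_1+sx_2}{t}\Big)
$$

shows that $P_s\mu\cdot P_{t-s}\psi$ is a mixture of translates of $G_r$, with total mass $\langle P_t\mu,\psi\rangle$. For any two translates, $\mathcal E(G_r(\cdot-a),G_r(\cdot-a'))=(G_{2r}*\Gamma)(a-a')\le k(r)$. Finally, $r\ge\min(s,t-s)/2$. ∎

**Lemma A.2.** *Let $\kappa_R(t)=\sup_x\big(G_{2t}*(\Gamma1_{\{|\cdot|>R\}})\big)(x)$. Then $\int_0^\infty\kappa_R(t)\,dt\to0$ as $R\to\infty$.*

*Proof.* Since $\kappa_R\le k$, it suffices to show that $\kappa_R(t)\to0$ for each $t$. The function $G_{2t}*\Gamma$ vanishes at infinity, by the Riemann–Lebesgue lemma. For $x$ in a fixed ball, $G_{2t}(x-y)\le CG_{4t}(y)$, and $\int_{|y|>R}G_{4t}(y)\Gamma(y)\,dy\to0$. ∎

*Proof of Proposition 2.2.* Fix $p\ge2$, $T>0$ and a nonzero $\nu\in\mathcal M_H$ with $\nu\ge\mu$. For a predictable field $f$, set

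$$
\mathcal N(f)=\sup_{t\le T,\,x}\frac{e^{-\lambda t}\|f(t,x)\|_p}{P_t\nu(x)},\qquad \mathcal If(t,x)=\int_0^t\!\!\int G_{t-s}(x-y)f(s,y)\,W(ds,dy).
$$

The Burkholder–Davis–Gundy and Minkowski inequalities, followed by Lemma A.1 with $\psi=\delta_x$, give

$$
\begin{aligned}
\|\mathcal If(t,x)\|_p^2&\le C_p\int_0^t\mathcal E\big(G_{t-s}(x-\cdot)\|f(s,\cdot)\|_p\big)\,ds\\
&\le C_p\,\mathcal N(f)^2\,P_t\nu(x)^2\int_0^te^{2\lambda s}\big\{k(s/2)+k((t-s)/2)\big\}\,ds .
\end{aligned}\tag{A.1}
$$

Since $k$ is nonincreasing, $\int_0^te^{-2\lambda(t-s)}k(s/2)\,ds\le\int_0^te^{-2\lambda s}k(s/2)\,ds$. Hence

$$
\mathcal N(\mathcal If)^2\le2C_p\,\mathcal N(f)^2\int_0^\infty e^{-2\lambda s}k(s/2)\,ds .
$$

For $\lambda$ large, independently of $\nu$, the Picard maps of (2.1) and (2.2) are therefore contractions for $\mathcal N$, with constant $1/2$. This gives existence, uniqueness and linearity. With $\nu=\mu$, it gives the first bound in (2.3). The second follows from (A.1), with $\varepsilon(t)^2=C\int_0^tk(s/2)\,ds$.

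Nonnegativity follows by the usual regularization. Let $w^\epsilon$ solve (2.2) with $b(s,y)W(ds,dy)$ replaced by $\mathcal W^\epsilon(ds,y)\,dy$, where

$$
\mathcal W^\epsilon(t,y)=\int_0^t\!\!\int G_\epsilon(y-y')b(s,y')\,W(ds,dy').
$$

Expanding in iterated integrals shows that $w^\epsilon(t,x)$ is the average, with respect to $G_t(x-y)\mu(dy)$ and a Brownian bridge $B$ from $y$ to $x$, of the stochastic exponential of $\int_0^t\mathcal W^\epsilon(ds,B_s)$. Hence $w^\epsilon\ge0$.

Because $\mathcal E(P_\epsilon f)\le\mathcal E(f)$, estimate (A.1) holds uniformly in $\epsilon$. So the Picard series of $w^\epsilon$ is dominated by a geometric series, uniformly in $\epsilon$. By induction and dominated convergence, each of its terms converges in $L^2(\Omega)$ to the corresponding term for $w$. Thus $w^\epsilon(t,x)\to w(t,x)$, and $w\ge0$. ∎
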